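\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\surj}{\twoheadrightarrow}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\hh}{\operatorname{ht}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fI}{\mathfrak I}
\newcommand{\fK}{\mathfrak K}
\newcommand{\CJ}{\mathcal J}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BA}{\mathbb A}
\newcommand{\ve}{\varepsilon}
\title{Nori's Question over Regular Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
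\maketitle

\section{Introduction}

Let $A$ be a commutative Noetherian ring and let $I$ be an ideal of $A[T]$.
Generators of $I/I^2$ do not always lift to generators of $I$. Refining a
theorem of Mohan Kumar \cite{MK}, Mandal \cite{Ma1} showed that $n$ generators
do lift when $I$ contains a monic polynomial and $n\ge\dim(A[T]/I)+2$. In the
absence of a monic polynomial, one assumes that the problem is already solved
at $T=0$. Even then there are counterexamples over singular rings
(\cite{BS}, Example 6.4). Guided by a theorem in topology, Nori (see
\cite{Ma2}) raised the following question for smooth affine algebras. We state
it for regular rings.

\begin{question}\label{nori}
Let $A$ be a regular ring of dimension $d$ and let $P$ be a projective
$A$-module of rank $n$, where $2n\ge d+3$. Let $I\subset A[T]$ be an ideal of
height $n$. Does every surjection $P[T]\surj I/(I^2T)$ lift to a surjection
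$P[T]\surj I$?
\end{question}

Suppose that $A$ is essentially of finite type over an infinite perfect field.
Mandal and Varma \cite{MV} treated local rings, Bhatwadekar and Sridharan
\cite{BS} treated $n=d$, and Bhatwadekar and Keshari (\cite{BK}, Theorem 4.13)
gave an affirmative answer in general. Their result is the main theorem of the
thesis \cite{K}. Later, Das \cite{D} removed perfectness in the local case,
and Keshari and Tikader (\cite{KT}, Theorem 8.2) proved a local-global
principle for rings containing an infinite field. Banerjee and Das \cite{BD}
showed that smoothness is needed only along $V(I\cap A)$, and Jebasingh
\cite{J} treated certain singular rings. In the range $2n\geq d+3$ all these
results require an infinite field.

Call a regular local ring \emph{of unramified type} if it contains a field, or
if it dominates a discrete valuation ring with perfect residue field whose
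uniformizer is not in the square of the maximal ideal. This class contains all
unramified regular local rings. Our {\bf main result} is the following.

\begin{theorem}\label{main}
Let $A$ be a regular ring of dimension $d$ and let $P$ be a projective
$A$-module of rank $n$, where $2n\ge d+3$. Let $I\subset A[T]$ be an ideal with
$\dim(A[T]/I)\le n-2$, for instance an ideal of height $n$. Assume that every
maximal ideal $\mm\supset I\cap A$ satisfies at least one of the following:
\begin{itemize}
\item[(a)] $A_\mm$ is of unramified type;
\item[(b)] $\dim A_\mm\le n$;
\item[(c)] $(\dim A_\mm)!$ is a unit in $A_\mm$.
\end{itemize}
Then every surjection $P[T]\surj I/(I^2T)$ lifts to a surjection $P[T]\surj I$.
\end{theorem}

No finiteness or excellence hypothesis is made. Part (a) covers every regular
ring containing a field, finite or infinite, and every smooth algebra over
$\BZ$ or over the integers of a number field. Parts (b) and (c) allow arbitrary
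ramification. In particular, Question \ref{nori} has an affirmative answer for
\emph{all} regular rings when $n=d$, and for all regular rings of dimension at
most $4$. The bound $2n\ge d+3$ is optimal for every $n$ (\ref{sharp}).

We do not settle Question \ref{nori} completely. By the local-global principle
(\ref{lg}), what remains is the case of a ramified regular local ring with
$d>n$ and residue characteristic $p\le d$. This first occurs for $d=5$, $n=4$.

The proof of (c) also gives a case of the Bass--Quillen conjecture.

\begin{theorem}\label{bq}
Let $A$ be a regular ring of dimension $d$ in which $d!$ is a unit. Then every
projective $A[T]$-module of rank $\ge(d+3)/2$ is extended from $A$.
\end{theorem}

This was known for rank $\geq d$ by Rao \cite{Ra}, and for rings of positive
characteristic, with the bound $d/2+1$, by Roitman \cite{Ro}.

Several ideas are taken from earlier work. Section 2 reworks the subtraction
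principle and the patching steps of \cite{BK}. The reduction to a monic
polynomial in (a) follows \cite{MV}. The embeddings by general position in (b)
and (c) imitate Pontryagin's proof of the suspension theorem. In (c), making
most entries of a row constant and then extracting a root goes back to Roitman
and Rao, the root is suggested by the Witt vector action on $NK$-groups
\cite{W}, and the last step uses Boraty\'nski's construction \cite{Bo}.

Section 1 collects preliminaries and Section 2 contains the subtraction
principle. Section 3 reduces the question to local rings, Section 4 proves the
two theorems above, and Section 5 gives an application and the example.

\section{Preliminaries}

Rings are commutative and Noetherian, and projective modules are finitely
generated. The Jacobson radical of $R$ is $\CJ(R)$. For $f\in P^*$ we write
$(f)$ for the ideal $f(P)$, and $f\equiv g \bmod L$ means $f-g\in LP^*$. The
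group generated by the transvections of $P$ is $E(P)$. The empty set has
dimension $-\infty$, and the unit ideal has infinite height.

For a constructible set $X$, let $\delta(X)$ be the least $e$ such that $X$ is
a finite union of locally closed sets of dimension $\le e$ (compare
\cite{Pl}). Put $\delta(R)=\delta(\Spec R)$. We need two general position
lemmas. The second is a form of the Eisenbud--Evans theorem \cite{EE}.

\begin{lemma}\label{slice}
Let $W$ be a Noetherian scheme over $R[u_1,\dots,u_N]$. Let $G\subset R$ be an
additive subgroup with infinite image in every residue field of $W$. Then there
is $c\in G^N$ with $\dim (W\cap\{u=c\})\le\dim W-N$. One $c$ can be chosen for
finitely many such $W$.
\end{lemma}

\begin{proof}
The elements $c_N\in G$ for which $u_N-c_N$ vanishes at a given generic point
of $W$ form at most one coset of a subgroup of infinite index. Finitely many
such cosets do not cover $G$, by B.~H.~Neumann's lemma. So a suitable $c_N$
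lowers the dimension. Repeat with the other variables.
\end{proof}

\begin{lemma}\label{ee}
Let $P$ be a projective $R$-module of rank $r$, let $f\in P^*$ and let $L$ be
an ideal. Given finitely many constructible sets $X\subset\Spec R$, there is
$f'\equiv f\bmod L$ such that the primes in $V(f')\setminus V(L)$ have height
$\ge r$ and, for each $X$,
\[\delta\big(X\cap V(f')\setminus V(L)\big)\le\delta(X)-r .\]
\end{lemma}

\begin{proof}
Partition $\Spec R\setminus V(L)$ into locally closed sets $X_j$, refining
decompositions that compute the numbers $\delta(X)$. It suffices to arrange
that the points of $X_j\cap V(f')$ have height $\ge r$ in $X_j$. Let
$g_1,\dots,g_N$ generate $LP^*$ and let $W_j\subset\BA^N_{X_j}$ be defined by
$f+\sum u_ig_i=0$. Its points have height $\ge r$ in $\BA^N_{X_j}$, and its
fibres over $X_j$ are linear. Hence the generic points of the $W_j$ lie over
distinct primes $\mathfrak p_1,\dots,\mathfrak p_k$, which we order so that
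$\mathfrak p_i\not\subset\mathfrak p_l$ for $i<l$.

We choose $c\in R$ so that $u_N-c$ vanishes at none of these points. This
excludes at most one class modulo each $\mathfrak p_l$, which can be avoided by
adding to $c$ an element of $\bigcap_{i<l}\mathfrak p_i\setminus\mathfrak p_l$.
The slices $W_j\cap\{u_N=c\}$ again have linear fibres, and their points have
height $\ge r$ in $\BA^{N-1}_{X_j}$. Now repeat.
\end{proof}

The theorems of Serre and Bass follow from (\ref{ee}) in the usual way, with
$\delta$ in place of dimension. Thus, if $r>\delta(V(\CJ(R)))$, then projective
modules of rank $r$ have a unimodular element, $E_{r+1}(R)$ is transitive on
unimodular rows, stably free modules of rank $r$ are free, and
$GL_{r+1}(R)=GL_r(R)E_{r+1}(R)$.

We often use the following form of Nakayama's lemma. If $K+L=I$ with
$L\subset I^2$, then $I=K+(e)$ for some $e\in L$ with $e(1-e)\in K$. Moreover,
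$K=I\cap I'$ for a unique ideal $I'$ comaximal with $I$, and $I'+L=R$.
Conversely, if $K=I\cap I'$ and $I'+L=R$, then $K+L=I$.

\begin{definition}
Fix a projective $R$-module $P$ of rank $n\ge2$. An \emph{oriented ideal} is a
pair $\xi=(I,\omega)$, where $\omega:P\surj I/I^2$. It is \emph{global} if
$\omega$ lifts to a surjection $P\surj I$, and \emph{small} if
$\delta(V(I))\le n-2$. If $f:P\to I$ lifts $\omega$, then $(f)=I\cap I'$ as
above, and $f$ also orients $I'$. We call $(I',f)$ a \emph{residual} of $\xi$.
\end{definition}

By (\ref{ee}), $\xi$ has a residual of height $\ge n$ with
$\delta(V(I'))\le\delta(R)-n$, and $V(I')$ can be made to avoid any given
constructible set $X$ with $\delta(X)<n$.

We now quote the results that will be used. Transvections of $P/IP$ lift to
automorphisms of $P$ (\cite{BR}, Proposition 4.1). So composing $\omega$ with
an element of $E(P/IP)$ does not affect whether $\xi$ is global.

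\begin{lemma}[\cite{K}, Lemmas 2.3, 2.4]\label{square}
Let $(\phi,f_1,f_2):Q\oplus R^2\surj I$ and let $\mu$ be a unit modulo $I$.
Then the orientation $(\phi,f_1,\mu^2f_2)$ of $I$ is global. If $Q/IQ$ is free,
so is the orientation $\mu^2(\phi,f_1,f_2)$.
\end{lemma}

\begin{proposition}[Bhatwadekar; last proposition of \cite{K}, Chapter 1]
\label{bh}
Let $P=P_1\oplus R$ have rank $n$, let $\hh I=n$, and let $s$ be a
non-zero-divisor modulo $I$. Suppose $\alpha:P\to I$ becomes surjective on
inverting $s$. Then there is $\ve\in E(P_s)$ such that $\beta=\alpha\ve$ lies
in $P^*$ and $(\beta)\subset I$ has height $n$.
\end{proposition}

\begin{theorem}[Mandal \cite{Ma1}]\label{mandal}
If $I\subset B[X]$ contains a monic polynomial and $n\ge\dim(B[X]/I)+2$, then
any $n$ generators of $I/I^2$ lift to generators of $I$.
\end{theorem}

\begin{theorem}\label{pop}
Let $A$ be a localization of a regular local ring of unramified type. Then
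every unimodular row $F$ of length $n\ge3$ over $A[T]$ equals $F(0)\gamma$ for
some $\gamma\in E_n(A[T])$.
\end{theorem}

Indeed, projective $A[T]$-modules are extended by Lindel and Popescu \cite{Po}.
Also $SL_n(A[T])=SL_n(A)E_n(A[T])$, by (\cite{St}, Theorem 1.5) together with
Popescu's theorem that $A$ is a filtered limit of smooth algebras over a prime
field or over the given valuation ring.

\begin{theorem}[Suslin \cite{Su}]\label{suslin}
A unimodular row of length $r+1$, one of whose entries is an $r!$-th power, is
the first row of an invertible matrix.
\end{theorem}

\begin{lemma}[Quillen \cite{Q}; see \cite{Pl}]\label{quillen}
Let $s+t=1$ and let $M$ be projective. An automorphism of $M_{st}$ that is
isotopic to the identity equals $\iota_1\iota_2$, where $\iota_1$ is an
automorphism of $M_t$ with $\iota_1\equiv1\bmod s$ and $\iota_2$ is an
automorphism of $M_s$. Hence isotopic gluing matrices give isomorphic modules.
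\end{lemma}

Here an isotopy is an automorphism depending polynomially on one parameter.

\section{Subtraction Principle}

Throughout this section $P=P_1\oplus R$ has rank $n$. The first lemma is Mohan
Kumar's.

\begin{lemma}\label{mk}
Let $\Phi_1\in P_1^*$, let $K=(\Phi_1)+K^2$ and let $a\in R$. Then the
orientation $(\Phi_1,a)$ of $K+(a)$ is global.
\end{lemma}

\begin{proof}
Write $K=(\Phi_1)+(e)$ with $e\in K^2$ and $e(1-e)\in(\Phi_1)$. Then
$(\Phi_1,e+(1-e)a)$ is a surjective lift.
\end{proof}

The next lemma lets us move one component of the zero set of a section while
keeping the other component fixed.

\begin{lemma}\label{surgery}
Let $K=(\Phi_1)+K^2$ with $\delta(V(K))\le n-2$, and let $I=K+(a)$. Let
$\Psi\equiv(\Phi_1,a)\bmod I^2$ and write $(\Psi)=I\cap I'$ with $I+I'=R$. Let
$L\subset I'$ be an ideal with $L+K=R$. Then there is $\ve\in E(P)$ such that
\[\Psi\ve=(\Psi_1,\beta),\qquad \Psi_1\equiv\Phi_1\bmod K^2,\qquad
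\beta\equiv a\bmod K.\]
Write $(\Psi_1)=K\cap K'$ with $K+K'=R$, choose $e\in K'L$ with
$e\equiv1\bmod K$, and put $\eta=(0,e)\ve^{-1}$. For every $x\in R$ we have
\[(\Psi+x\eta)=(K+(a+x))\cap I',\]
and $\Psi+x\eta$ orients $K+(a+x)$ by $(\Phi_1,a+x)$, up to transvections.
\end{lemma}

\begin{proof}
As $I^2=aI+KI$, we have $\Psi\equiv(\Phi_1,0)+aw\bmod KI$ for some
$w=(w_1,c)\equiv(0,1)\bmod I$. The element $w$ is unimodular on $V(I)$. It is
unimodular on $V(K)\setminus V(I)$ because $\Psi$ is unimodular there. By
(\ref{ee}), there are $\zeta\in P_1^*$ and $q\in P_1$ such that
$w_1'=w_1+c\zeta$ satisfies $w_1'(q)\equiv1\bmod K$. Apply successively the
transvections that send $(v,z)\in P_1^*\oplus R$ to
\[(v+z\zeta,\,z),\qquad (v,\,z+(1-c)v(q)),\qquad (v-zw_1',\,z).\]
Their composite $\ve_1$ is the identity modulo $I$, and
$w\ve_1\equiv(0,1)\bmod K$. Hence $\Psi\ve_1\equiv(\Phi_1,a)\bmod KI$. Let
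$\beta$ be the last component of $\Psi\ve_1$. Since $KI=\beta K+K^2$, one more
transvection gives the required $\ve$.

We have $K'+(\beta)=I'$, by the uniqueness of $I'$. Finally,
$(\Psi+x\eta)\ve=(\Psi_1,\beta+ex)$, and $\beta+ex$ is congruent to $a+x$
modulo $K$ and to $\beta$ modulo $K'$. The assertions follow.
\end{proof}

\begin{theorem}[Subtraction Principle]\label{sub}
Assume $\delta(R)\le2n-3$. Let $(\Psi)=I\cap I'$ with $I+I'=R$, and suppose
$(I,\Psi)$ is small and global. Let $L\subset I'^2$ be comaximal with $I$.
Assume that the closed points of $V(L)$ lie in a constructible set $X$ with
$\delta(X)\le n-2$. Then there is a surjection $P\surj I'$ congruent to $\Psi$
modulo $L$.

In particular, if two small oriented ideals are residual to each other and one
is global, then so is the other.
\end{theorem}

\begin{proof}
Let $(\Phi_1,a):P\surj I$ be congruent to $\Psi$ modulo $I^2$. By (\ref{ee}),
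we can change $\Phi_1$ modulo $a^2$ so that $K=(\Phi_1)$ satisfies
$\delta(V(K)\setminus V(a))\le n-2$ and $V(K)\cap X\subset V(a)$. Since
$V(K)\cap V(a)=V(I)$, we get $\delta(V(K))\le n-2$ and $K+L=R$. Apply
(\ref{surgery}) with $x=1-a$, noting that $\eta\in LP^*$. For the last
assertion take $L=I'^2$.
\end{proof}

\begin{lemma}\label{support}
Let $R$ be a domain with
\begin{equation}\label{dim}
\dim R\le2n-2,\qquad\delta(R)\le2n-3 .
\end{equation}
Let $P=Q\oplus R^2$, let $s\ne0$ be such that $P_s$ is free, and let
$\xi=(I,\omega)$ be small and global over $R_s$. Assume one of the following:
\begin{itemize}
\item[(i)] $\xi$ has a residual comaximal with $s$;
\item[(ii)] $\xi$ is global over a flat $R$-algebra $R'$ with $R/sR=R'/sR'$.
\end{itemize}
Then there is an oriented ideal $\xi_2=(I_2,\omega_2)$ with $\hh I_2\ge n$ and
$s\in\sqrt{I_2}$, which is global if and only if $\xi$ is. This equivalence
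also holds over every flat $R$-algebra that satisfies \eqref{dim} and over
which $\xi$ is small.
\end{lemma}

\begin{proof}
In case (ii) we have $I^2/sI^2=I^2R'/sI^2R'$. So $\omega$ has a lift $f$ that
is congruent modulo $sI^2R'$ to a surjective lift over $R'$. The module
$I/((f)+sI)$ is killed by $s$ and vanishes over $R'$, so it is zero. Thus (i)
holds in both cases.

Choose $f$ as in (i), so that $(f)+sI^2=I$. Changing $f$ modulo $sI^2$, we get
a residual $\xi_1=(I_1,\omega_1)$ with $I_1+(s)=R$, $\hh I_1\ge n$ and
$\delta(V(I_1))\le n-3$. If $I_1=R$, take $\xi_2=\xi_1$. Otherwise (\ref{sub})
gives a surjective lift $G$ of $\omega_1$ over $R_s$. Apply (\ref{bh}) to
$\alpha=s^{2k}G$ with $k$ large. We obtain $(\beta)=I_1\cap I_2$ with
$\hh I_2\ge n$ and $s\in\sqrt{I_2}$. Put $\xi_2=(I_2,\beta)$.

Up to transvections, $\beta$ orients $I_1$ by $s^{2k}\omega_1$. The module
$Q/I_1Q$ is stably free of rank $n-2$, hence free. By (\ref{square}), applied
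to $s^k$ and to its inverse modulo $I_1$, the pair $(I_1,\beta)$ is global if
and only if $\xi_1$ is. Ideals of height $\ge n$ are small by \eqref{dim}. So
two applications of (\ref{sub}) give the equivalence. The same argument works
after a flat base change as in the statement, since heights do not decrease.
\end{proof}

\section{Local-global Principle}

In this section $P$ is a projective $A$-module of rank $n$, and ideals of
$A[T]$ are oriented by $P[T]$. The following lemma was proved in (\cite{BS},
Lemma 3.5) for regular rings containing a field, using the Bass--Quillen
property. Rescaling $T$ makes that hypothesis unnecessary.

\begin{lemma}\label{scale}
Let $\phi:P[T]\surj I/(I^2T)$ and let $J\subset I\cap A$ be an ideal of $A$. If
$\phi$ has a surjective lift over $A_{1+J}$, then it has one over $A$.
\end{lemma}

\begin{proof}
Let $f:P[T]\to I$ lift $\phi$. There are $a\in J$, $b=1-a$ and a surjective
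lift $F=f+b^{-N}T\theta$ over $A_b$, with $N\ge1$ and $\theta\in I^2P[T]^*$.
Put $c=(1+a)^N$ and $e=b^Nc=(1-a^2)^N$, and define over $A$
\[G=f(eT)+cT\,\theta(eT).\]
The substitution $T\mapsto eT$ is the identity modulo $a^2T$, and $a\in I$. So
it preserves $I$, and $G\equiv f\bmod I^2T$.

Over $A_b$ we have $G=F(eT)$. Its image contains $a$ and agrees with $I_b$
modulo $a$, so it is $I_b$. To treat $V(b)$, we may take $N$ so large that
$\theta\in bP[T]^*$. Then $G\equiv f(0)\bmod b$. Since $a\in I(0)=(f(0))$, the
map $G$ is unimodular on $V(b)$. Hence $(G)=I$.
\end{proof}

\begin{lemma}\label{rel}
Assume $\dim A\le2n-3$ and $\delta(V(\CJ(A)))\le n-2$. Then $A[T]$ satisfies
\eqref{dim} and $P\simeq Q\oplus A^2$. Moreover:
\begin{itemize}
\item[(i)] every orientation of an ideal $I\subset A[T]$ lifts to a surjection
$\phi:P[T]\surj I/(I^2T)$;
\item[(ii)] if the oriented ideal is small and global, every such $\phi$ lifts
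to a surjection onto $I$.
\end{itemize}
\end{lemma}

\begin{proof}
The complement of $V(\CJ(A))$ in $\Spec A$ has dimension $<\dim A$. Hence
$\delta(A[T])\le\max(\dim A,n-1)\le2n-3$. The splitting of $P$ is Serre's
theorem. The closed points of $V(T)$ lie in $X=V(\CJ(A),T)$, and
$\delta(X)\le n-2$. For (i), take a residual that avoids $X$.

For (ii), choose a lift $f$ of $\phi$ with small residual $(I',f)$. Then $I'$
is comaximal with $I^2T$, and $(I',f)$ is global by (\ref{sub}). Apply
(\ref{sub}) again, with the roles of $I$ and $I'$ exchanged and $L=I^2T$. This
is allowed because the closed points of $V(L)$ lie in $V(I)\cup X$.
\end{proof}

\begin{theorem}\label{lg}
Let $A$ be a domain of dimension $\le2n-3$ and let $\dim(A[T]/I)\le n-2$. If
$\phi:P[T]\surj I/(I^2T)$ has a surjective lift over $A_\mm$ for every maximal
ideal $\mm\supset I\cap A$, then it has one over $A$.
\end{theorem}

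\begin{proof}
Let $J=I\cap A$. We claim that $\delta(V(J))\le n-2$. Let $\mathfrak p$ be a
minimal prime of $J$, let $\fP\supset I$ lie over it, and put
$B=A/\mathfrak p$. If $\fP=\mathfrak p[T]$, then $\dim B<n-2$. Otherwise
$(A[T]/\fP)_s$ is finite over $B_s$ for some $s\neq0$, and
$\dim (B/sB)\le\dim B-1\le\dim B_s\le n-2$. This proves the claim.

If $J=A$, then $\phi(0)$ is a lift. Otherwise, by (\ref{scale}), we may assume
$J\subset\CJ(A)$. Then (\ref{rel}) applies to $A$, and to $A_{1+\mathfrak a}$
for every proper ideal $\mathfrak a$. So it suffices to show that the oriented
ideal $\xi$ defined by $\phi$ is global.

Suppose it is not. Choose $\mathfrak a$ maximal such that $\xi$ is not global
over $A_{1+\mathfrak a}$, and replace $A$ by $A_{1+\mathfrak a}$. Take a
maximal ideal $\mm$ and $s\notin\mm$ such that $P_s$ is free and $\xi$ is
global over $A_s$. Then $s$ is not a unit. By the maximality of $\mathfrak a$,
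$\xi$ is global over $A'=A_{1+sA}$.

Now (\ref{support}) gives $\xi_2$, which is global over $A'$, and $I_2$
contains some $s^k$. By (\ref{rel}), $\omega_2$ lifts to a surjection onto
$I_2/(I_2^2T)$, and this has a surjective lift over $A'$. As
$A'=A_{1+s^kA}$, (\ref{scale}) shows that $\xi_2$ is global over $A$. Hence so
is $\xi$, a contradiction.
\end{proof}

\section{Main Theorem}

Until the final proofs, $(A,\mm)$ is a regular local ring of dimension
$d\le2n-3$, and ideals are oriented by free modules of rank $n$. Put
$R=A[T]$ and $S=T^{-1}$. Let $D=A(T)$ be obtained from $R$ by inverting the
monic polynomials. Then $D=A[S]_{(\mm,S)}[S^{-1}]$ and $\dim D=d$. Our aim is
to show that small oriented ideals of $R$ are global.

Call $I\subset R$ \emph{remote} if $I+\mm R=R$. Such an ideal is comaximal with
every monic polynomial, so $R/I^k=D/I^kD$. It contains an element of
$1+T\mm[T]$. Hence $ID$ contains a \emph{distinguished} polynomial, that is, a
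monic polynomial in $A[S]$ congruent to a power of $S$ modulo $\mm$.

Every oriented ideal has a remote residual of height $\ge n$. By (\ref{sub}),
it is enough to treat these. A proper remote ideal has height $\le d$, so we
may assume $n\le d$. This forces $n\ge3$.

\begin{lemma}\label{monic}
A remote oriented ideal of height $\ge n$ that is global over $D$ is global.
\end{lemma}

\begin{proof}
It is global over $R_s$ for some monic $s$. It has a remote residual, which is
comaximal with $s$. The ideal $I_2$ of (\ref{support}) contains a monic
polynomial, so (\ref{mandal}) applies.
\end{proof}

\subsection*{Rings of unramified type}

\begin{proposition}\label{casea}
If $A$ is of unramified type, every small oriented ideal of $R$ is global.
\end{proposition}

\begin{proof}
We use induction on $d$. The class of rings is stable under localization at
primes and under completion. Let $\xi=(I,\omega)$ be proper of height $\ge n$.

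Suppose first that $A$ is complete. By Cohen's theorem,
$A=V[[x_1,\dots,x_{d-1}]]$ for a complete discrete valuation ring $(V,\pi)$.
Since $\hh(I\cap A)\ge n-1\ge2$, there is $h\in I\cap A$ outside $\pi A$. By
Weierstrass preparation, after a change of variables we may assume that
$A=A_0[[X]]$, that $h\in A_0[X]$ is monic, and that $A_0[X]/(h^2)=A/(h^2)$.
The ideal $I_0=I\cap A_0[T][X]$ generates $I$. It has the same quotient ring
and the same conormal module as $I$. So $\xi$ is global by (\ref{mandal}).

The completion of $A$ is reached by completing successively along $d$
parameters. It therefore suffices to deduce the result for $A$ from the result
for its $s$-adic completion $A'$, where $0\ne s\in\mm$. Put $R'=A'[T]$. By
induction, (\ref{rel}) and (\ref{lg}), $\xi$ is global over $A_s$. By
(\ref{support}) we may therefore assume that $s^k\in I$ for some $k\geq1$.

By (\ref{rel}), $\omega$ lifts to a row $F$ generating $IR'$ with
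$F(0)\in A^n$. Over $R'_s$ this row is unimodular, so $F=F(0)\gamma$ with
$\gamma\in E_n(R'_s)$, by (\ref{pop}). We have $R'_s=R_s+s^NR'$ for all $N$.
Approximating the elementary factors of $\gamma$, we find $\gamma'\in E_n(R_s)$
such that $\gamma^{-1}\gamma'$ lies in $SL_n(R')$ and is the identity modulo
$s^k$. The row
\[F\gamma^{-1}\gamma'=F(0)\gamma'\]
has entries in $R'\cap R_s=R$. It generates $IR'$ and is congruent to $F$
modulo $I^2R'$. By faithful flatness it is a surjective lift of $\omega$.
\end{proof}

\subsection*{Rings of dimension $n$}

The idea here is to normalize a curve in $\Spec A$ and embed the normalization
in an affine space over $A$, where it is a complete intersection. We then
project back by general position.

\begin{proposition}\label{caseb}
If $d=n$, every small oriented ideal of $R$ is global.
\end{proposition}

\begin{proof}
By (\ref{casea}) we may assume that $A$ has mixed characteristic $(0,p)$. Let
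$(I,\omega)$ be small.

\smallskip\noindent{\bf Step 1.} \emph{We may assume that $I$ is remote of
height $n$ and that $\hat A\otimes_A R/I$ is a finite product of fields.}

Since $\delta(R/pR)\le n-1$, some residual is comaximal with $p$. So $\omega$
has a lift $f$ with $I=(f)+(e)$ and $e\in pI^2$, and we may assume $e\neq0$.
For $h\in R^n$, the residual defined by $f+eh$ is comaximal with $e$. It is
thus remote, with quotient ring $R_e/(f+eh)$.

Let $p,x_1,\dots,x_{n-1}$ be a system of parameters of $A$ and put $x_n=T$. The
ring $\hat A$ is finite over $V[[x_1,\dots,x_{n-1}]]$, where $V$ is a Cohen
ring. So the derivations $\partial/\partial x_j$ extend to $\hat A_c[T]$ for
some $c\ne0$. Put $\varphi_i=f_i/e+\lambda x_i$. The Jacobian determinant
$\Delta$ of $\varphi$ is monic in $\lambda$, so it is nonzero for some
$\lambda\in\BZ$.

The scheme $\Spec\hat A[T]_e$ has characteristic zero and dimension $\le n$. Its
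closed subset $\Sigma$ where $c$ or $\Delta$ vanishes has dimension $<n$. By
(\ref{slice}) with $G=\BZ$, there is $u\in\BZ^n$ such that $V(\varphi+u)$
avoids $\Sigma$. At each point of $V(\varphi+u)$, the elements $\varphi_i+u_i$
are then linearly independent in the cotangent space. So this scheme is a
finite reduced set of points of height $n$. Take $h_i=\lambda x_i+u_i$ and
replace $(I,\omega)$ by the residual, using (\ref{sub}). We may assume that
this is a proper ideal. Denote its orientation by $f$.

\smallskip\noindent{\bf Step 2.}
Let $F=R/I$ and let $\sigma\in F$ be the inverse of $T$. It is a root of a
distinguished polynomial. So $A[\sigma]$ is local, finite over $A$ and of
dimension one, with total ring of fractions $F$. Its completion is reduced by
Step 1. Hence its normalization $O$ is finite over $A$. The ring $O$ is a
product of semilocal principal ideal domains, $\sigma\in\CJ(O)$ and
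$O[1/\sigma]=F$.

Write $O=A[t]/\fP$ with $t=(t_1,\dots,t_r)$ and $r\ge1$. Both $O$ and $A[t]$ are
regular, so $\fP/\fP^2$ has a basis $h_1,\dots,h_N$, where $N=n+r-1$. We use
the same letters for elements of $O$ and their lifts to $A[t]$. The kernel of
$D[t]\surj F$ is $\fI=(\fP,1-\sigma T)$, and $\fI/\fI^2$ is free of rank $n+r$
over $F$. If $\tau_i\in D$ have the same images as $t_i$, then
\[\Omega=f_1\wedge\dots\wedge f_n\wedge(t_1-\tau_1)\wedge\dots\wedge(t_r-\tau_r)\]
generates $\wedge^{n+r}(\fI/\fI^2)$ and does not depend on the choice of
$\tau$.

Every class in $F^*/F^{*2}$ contains an element $u\in O$ with all valuations
$0$ or $1$. Such an element divides $\sigma$, say $\sigma=u\sigma'$. Put
\[G_i=h_i\ \ (1\le i<N),\qquad G_N=1-u\sigma'T,\qquad G_0=uh_N .\]
We choose $u$ so that
\begin{equation}\label{wedge}
G_1\wedge\dots\wedge G_N\wedge G_0=\mu^2\,\Omega\quad\text{for some }\mu\in F^*.
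\end{equation}

Now change $h_1,\dots,h_{r+1}$ modulo $\fP^2$. This does not affect $G_0$,
because $n\ge3$. For $i\le r$, add to $h_i$ a high power of a monic polynomial
in $\fP\cap A[t_i]$. Then the top form of $h_i$ is a power of $t_i$, of degree
$>\deg_tG_0+1$. The ring $A[t]/(h_1,\dots,h_r)$ is finite over $A$, hence
semilocal. Make $h_{r+1}$ a unit at those of its maximal ideals that do not
contain $\fP$. Then the $h_i$ generate $\fP$. Since $u$ is a unit modulo $G_N$,
the elements $G_0,\dots,G_N$ generate $\fI$.

\smallskip\noindent{\bf Step 3.}
Replace $G_i$ by $G_i+\ell_iG_0$ for $1\le i\le N$, where $\ell_i\in D[t]$ has
degree $\le1$. This preserves \eqref{wedge}. The scheme
$C=V(G_1,\dots,G_N)$ is finite over $D$ for every $\ell$. We claim that for
suitable $\ell$ we have $\delta(C)\le1$ and $C\to\Spec D$ is a closed
immersion.

Let $M$ be the number of coefficients of $\ell$. The pairs $(z,\ell)$ with
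$z\in C\setminus V(G_0)$ form a scheme of dimension $\le d+r+M-N=M+1$. Next
consider the pairs $(\zeta,\ell)$, where $\zeta\subset C$ is a subscheme of
length two of a geometric fibre of $\BA^r_D$. The Hilbert scheme of such
subschemes of $\BA^r_D$ has dimension $d+2r$, and polynomials of degree $\le 1$
surject onto $\mathcal O_\zeta$. There are two cases.
\begin{itemize}
\item If $G_0$ is invertible on $\zeta$, there are $2N$ independent conditions
on $\ell$. These pairs have dimension $\le d+2r+M-2N<M$.
\item Otherwise $\zeta$ meets the finite set $V(\fI)$, and such $\zeta$ form a
family of dimension $r$. Also $G_0|_\zeta\ne0$, since $V(\fI)$ embeds in
$\Spec D$. So there are at least $N$ conditions on $\ell$. These pairs have
dimension $\le r+M-N<M$.
\end{itemize}
The residue fields of $D$ are infinite, since $T^i-T^j$ is a unit for $i\ne j$.
By (\ref{slice}), there is $\ell$ such that $\dim(C\setminus V(G_0))\le1$ and
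all geometric fibres of $C$ have length $\le1$. The claim follows by
Nakayama's lemma.

\smallskip\noindent{\bf Step 4.}
The ideal of $C$ is now $\fK=(K,t-\tau)$, with $K\subset D$ and $\tau\in D^r$.
So $\fK/\fK^2=K/K^2\oplus(D/K)^r$. The generators $G_1,\dots,G_N$ give a
surjection $(D/K)^N\surj(D/K)^r$. As $N-r=n-1>\delta(C)$, elementary operations
turn this into the projection onto the last $r$ coordinates. After changing
$\tau$ modulo $K$, the generators of $\fK/\fK^2$ become
\[k_1,\dots,k_{n-1},\ t_1-\tau_1,\dots,t_r-\tau_r,\qquad k_i\in K.\]
Thus $K=(k_1,\dots,k_{n-1})+K^2$ and $ID=K+(G_0(\tau))$. By \eqref{wedge},
\[\pm k_1\wedge\dots\wedge k_{n-1}\wedge G_0(\tau)=\mu^2f_1\wedge\dots\wedge f_n .\]
The orientation $(\pm k_1,k_2,\dots,k_{n-1},G_0(\tau))$ is global by
(\ref{mk}). Since $SL_n(F)=E_n(F)$, (\ref{square}) shows that $f$ is global over
$D$. Now apply (\ref{monic}).
\end{proof}

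\subsection*{Rings in which $d!$ is a unit}

The idea here is that every oriented ideal is equivalent to a $d!$-th multiple,
in the following sense, and that Suslin's theorem applies to such multiples.

\begin{definition}
Let $I_0\subset R$ be remote with $\dim(R/I_0)\le n-2$, and let
$y=(y_1,\dots,y_{n-1})$ and $w$ generate $I_0$ modulo $I_0^2$. The ideal
$I_m=(y,w^m)+I_0^m$, oriented by $(y,w^m)$, is called an \emph{$m$-th
multiple}. It depends only on $y$ and $w$ modulo $I_0^{2m}$.
\end{definition}

\begin{lemma}\label{good}
Let $(I,f)$ be proper, remote and of height $\ge n$. There is $g\in A[S]^n$
such that $g\equiv S^kf\bmod I^2D$ for some $k$, $g_n$ is distinguished, and
$\dim (A[S]/(g))\le n-2$.
\end{lemma}

\begin{proof}
The ideal $\bar I=ID\cap A[S]$ has height $\ge n$ and contains a distinguished
polynomial $q$. Since $I=\mm I+I^2$, we may assume $f_n\in\mm R$. Take $k$ with
$S^kf\in A[S]^n$, and put $g_n=S^kf_n+q^l$ with $l$ large. Apply (\ref{ee})
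over $A[S]/(g_n)$ to $(S^kf_1,\dots,S^kf_{n-1})$, with $L=\bar I^2$. Then all
components of $V(g)$ have dimension $\le d+1-n\le n-2$.
\end{proof}

\begin{proposition}\label{root}
Let $m\geq1$ be an integer that is a unit in $A$. Let $g\in A[S]^n$, with $g_n$
distinguished and $\dim(A[S]/(g))\le n-2$. Let $a\in SA[S]$, put $I_1=(g,a)D$,
and assume $a\in I_1^2$. Then there is $g^*\in D^n$ with
$g^*\equiv g\bmod I_1^2$ such that the residual of $I_1$ defined by $g^*$ is, up
to transvections, the extension to $D$ of an $m$-th multiple.

If $I_1=D$, we can also arrange that $(g^*,a^*)\in(g,a)GL_{n+1}(D)$ for some
$a^*\in D$.
\end{proposition}

\begin{proof}
{\bf Step 1.}
The ring $H=A[S]/(g_n)$ is local and finite over $A$, and $a$ is not a unit in
it. Let $Y\subset\Spec A$ be the image of $V(g,a)$, so that $\dim Y\le n-2$.
Replace $g_i$ by $g_i+a(u_i+u_i'S)$ for $i<n$, with $u_i,u_i'\in A$. We compare
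the following dimensions and numbers of conditions on the parameters.
\begin{itemize}
\item $\Spec H_a$ has dimension $\le d-1$, and each point imposes $n-1$
conditions.
\item The part of $\Spec H_a$ lying over $Y$ has dimension $\le n-2$.
\item The monic quadratic factors of $g_n$ form a finite $A$-scheme. Each one
modulo which $a$ is invertible imposes $2(n-1)>d$ conditions.
\end{itemize}
All these points lie over non-maximal primes of $A$, so (\ref{slice}) applies
with $G=A$. We may thus assume that $E=A[S]/(g)$ has these properties:
$\dim E_a\le d-n\le n-3$; the preimage of $Y$ in $\Spec E$ is $V(a)$; and the
fibres outside $Y$ have length $\le1$. If $E_a=0$, the residual is the unit
ideal and we are done. Assume $E_a\ne0$.

The cokernel of $A\to E$ is supported on $Y$. Hence $a^ME$ lies in the image of
$A$ for some $M\ge1$. Let $b\in\mm$ map to $a^M$. Then $b\in I_1$ and
$E_a=A_b/\fb$ for some ideal $\fb$. If $\sigma\in A_b$ maps to $S$, then
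$gA_b[S]=(\fb,S-\sigma)$.

We have $E_S=D/gD$, and $a$ generates an idempotent ideal of this ring. So
$E_a$ is a direct factor of $E_S$, and its idempotent is a multiple of $a$.
Hence $S^j=ah$ in $E_a$ for some $j$ and some $h\in E$. Consequently, for every
$N$,
\begin{equation}\label{nil}
\sigma^k\in b^NA+\fb\qquad\text{for all large }k .
\end{equation}

\smallskip\noindent{\bf Step 2.}
The row $g$ generates $(S-\sigma)$ in $E_a[S]$, so its derivative $g'(\sigma)$
is unimodular over $E_a$. Choose $\ve_0\in E_n(A_b)$ with
$g'(\sigma)\ve_0\equiv(0,\dots,0,1)\bmod\fb$. Put
$(y_1,\dots,y_n)=g(\sigma)\ve_0$ and replace $\sigma$ by $\sigma-y_n$. With
$y=(y_1,\dots,y_{n-1})$, Taylor's formula gives
\[g\ve_0\equiv(y,S-\sigma)\bmod(\fb,S-\sigma)^2 .\]
Setting $S=\sigma$ shows that $\fb=(y)+\fb^2$.

Let $K=\fb D_b$. Then $\dim(D_b/K)\le\dim E_a+1\le n-2$. Apply (\ref{surgery})
over $D_b$ to $g\ve_0$, with $I'=L=D_b$. We get $\eta\in D_b^n$ such that, for
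every $x$, the row $g+x\eta$ generates $K+(S-\sigma+x)$. It orients this ideal
by $(y,S-\sigma+x)$, up to transvections. Fix $N$ with $b^N\eta\in b^2D^n$.

\smallskip\noindent{\bf Step 3.}
The series $(1-X)^{1/m}$ has coefficients in $\BZ[1/m]$. Let $W$ be a long
truncation of it, and put $w=W(\sigma T)$. By \eqref{nil}, there is $x\in b^ND$
with
\[S-\sigma+x\equiv Sw^m\bmod K .\]
Put $g^*=g+x\eta$. Then $g^*\equiv g\bmod b^2$, so $g^*\equiv g\bmod I_1^2$ and
$V(g^*,b)=V(I_1)$. Thus the residual is comaximal with $b$ and can be computed
in $D_b$. There it is $K+(w^m)$, oriented up to transvections by $(y,Sw^m)$, or
equivalently by $(Sy_1,y_2,\dots,y_{n-1},w^m)$.

Let $I_0=R\cap(\fb,w)R_b$. The element $1-(1-w)^k$ is a multiple of $w$. So
\eqref{nil} shows that $I_0$ meets $1+bR$. Hence $I_0$ is remote and
$R/I_0^k=D_b/(K,w)^k$ for all $k$. Choosing representatives in $R$ modulo
$I_0^{2m}$, we see that the residual is extended from an $m$-th multiple.

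\smallskip\noindent{\bf Step 4.}
Suppose $I_1=D$. In the notation of (\ref{surgery}), the row $(g,a)$ is
elementarily equivalent over $D_b$ to $(\Psi_1,\beta,a)$, where
$\beta\equiv S-\sigma\bmod K$. Adding a multiple of $\beta$ to $a$, we get an
element $\alpha\equiv a(\sigma)\bmod K$. This is a unit modulo $K$, so
$e\in K'\subset(\Psi_1,\alpha)$. Adding $ex$ to $\beta$ is therefore an
elementary operation. Conjugating it back, we obtain a matrix $\nu$ over $D_b$,
independent of $x$, with $\nu^2=0$ and $(g,a)(1+x\nu)=(g+x\eta,a^*)$. Choose
$N$ in Step 2 so large that $b^N\nu$ has entries in $D$. Then
$1+x\nu\in GL_{n+1}(D)$.
\end{proof}

\begin{lemma}\label{rows}
Let $B$ be a ring and $f\in B^n$, $n\geq 2$. Let $(f)=I\cap I'$ with $I+I'=B$,
and let $c$ be a unit modulo $I$ with $c\equiv1\bmod I'$. The isomorphism class
of the kernel of $(f,c)$ depends only on $I$, on $c$ modulo $I$, and on the
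orientation $f$ of $I$ up to $E_n(B/I)$.
\end{lemma}

\begin{proof}
Let $(f',c')$ be a second such row. After elementary operations,
$f'\equiv f\bmod I^2$ and $c'=c$. We claim that $f'=f\Gamma$ with
$\Gamma\in E_n(B_{1+I})$. Changing one entry at a time, we may assume that the
rows differ only in the first entry. After elementary operations we then have
$f'_1=vf_1$, with $v\in1+(f_1)$ a unit. Finally, $(vf_1,f_2)$, $(f_1,vf_2)$ and
$(f_1,f_2)$ are elementarily equivalent. This proves the claim.

Choose $s\in I$ so that, with $t=1-s$, the relation $f'=f\Gamma$ holds with
$\Gamma\in E_n(B_t)$ and $c$ is a unit in $B_t$. Over $B_s$ write
$c=1+fq=1+f'q'$, with columns $q,q'$. The kernel of $(f,c)$ is identified over
$B_t$ with $B_t^n$ by projection. Over $B_s$ it is the isomorphic image of
$z\mapsto(z+qfz,-fz)$. So its gluing matrix is $1+qf$. The other gluing matrix
is $1+q'f'$. Moving $q'$ linearly to $\Gamma^{-1}q$ gives an isotopy from this
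to $\Gamma^{-1}(1+qf)\Gamma$, which is isotopic to $1+qf$. Apply
(\ref{quillen}).
\end{proof}

\begin{proposition}\label{free}
If $d!$ is a unit in $A$, then projective $R$-modules of rank $\ge(d+3)/2$ are
free.
\end{proposition}

\begin{proof}
Projective $R$-modules are stably free, since $A$ is regular and local. So it
suffices to show that the kernel of a unimodular row $(f,c)$ of length $n+1$ is
free, for every $n\geq(d+3)/2$. By the affine Horrocks theorem
(\cite{Q}, Theorem 3), it is enough to do this over $D$.

By (\ref{ee}), we may assume that $I=(f)$ is remote of height $\ge n$. We may
also assume $I\ne R$, so that $n\le d$. Take $g$ as in (\ref{good}), and write
$gD=ID\cap I'$. Choose $a\in D$ with $a\equiv c\bmod ID$ and
$a\equiv1\bmod I'$. By (\ref{rows}), the kernels of $(f,c)$ and $(g,a)$ over
$D$ are isomorphic. Multiplying $a$ by a unit, assume $a\in SA[S]$.

Apply (\ref{root}) with $m=d!$. Then (\ref{rows}) identifies the kernel of
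$(g^*,a^*)$ with that of a unimodular row of the form $(y,w^m,a')$. This is
free by (\ref{suslin}).
\end{proof}

\begin{proposition}\label{casec}
If $d!$ is a unit in $A$, every small oriented ideal of $R$ is global.
\end{proposition}

\begin{proof}
Put $m=d!$, and let $(I,\omega)$ be proper, remote and of height $\ge n$. Take
$g$ as in (\ref{good}). Choose $a\in I^2D$ with $ID=(g,a)D$. After multiplying
by a unit, we have $a\in SA[S]$. By (\ref{root}), (\ref{sub}) and (\ref{monic}),
it suffices to show that every $m$-th multiple $(I_m,(y,w^m))$ is global.

Put $f=(y,w)$ and $(f)=I_0\cap I'$. Changing $f$ modulo $I_0^{2m}$, we may
assume $\delta(V(I'))\le n-2$. Choose $s\in I_m$ with $t=1-s\in I'$, and a
column $q$ over $R_{st}$ with $fq=1$. Apply (\ref{suslin}) to the universal
unimodular row. This gives an invertible matrix $\gamma(f,q)$, polynomial in
$f$ and $q$, with first row $(y,w^m)$. Glue $R_t^n$ and $R_s^n$ along it to get
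a projective module $M$. The rows $(y,w^m)$ and $(1,0,\dots,0)$ glue to a
surjection $\Phi:M\surj I_m$.

By (\ref{free}), $M$ is free, so we can write $\Phi=(\Phi_1,c)$ as a row. After
an elementary transformation given by (\ref{ee}), the ideal $K=(\Phi_1)$
satisfies $\delta(V(K))\le n-2$ and $K+I'=R$.

It remains to compare the two orientations of $I_m$. Over $\bar R=R/K$ the row
$f$ generates $I_0\bar R$, which contains $s$. So $fq_0=1$ for some column
$q_0$ over $\bar R_s$. The line from $q$ to $q_0$ is an isotopy from
$\gamma(f,q)$ to $\gamma(f,q_0)$, and the latter matrix is defined over
$\bar R_s$. By (\ref{quillen}), $M/KM$ has a basis that agrees modulo $s$ with
the standard basis of $\bar R_t^n$. Hence
\[\Phi\gamma_1\equiv(y,w^m)\bmod I_m^2\qquad\text{for some }\gamma_1\in GL_n(\bar R).\]
As $\delta(\bar R)\le n-2$, we have $\gamma_1=\operatorname{diag}(\gamma_2,1)\ve$
with $\gamma_2\in GL_{n-1}(\bar R)$ and $\ve\in E_n(\bar R)$. The row
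$\Phi_1\gamma_2$ generates $K/K^2$. So the orientation $(\Phi_1\gamma_2,c)$ is
global by (\ref{mk}), and hence so is $(y,w^m)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A regular ring is a finite product of domains. So by (\ref{lg}) we may assume
that $A$ is local and satisfies (a), (b) or (c). By (\ref{rel}), it suffices to
show that small oriented ideals of $A[T]$ are global. For $\dim A<n$ this was
noted at the start of the section. The remaining cases are (\ref{casea}),
(\ref{caseb}) and (\ref{casec}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{bq}]
Apply (\ref{free}) to the local rings of $A$, and use Quillen's patching
theorem (\cite{Q}, Theorem 1).
\end{proof}

\section{Some Auxiliary Results}

Bhatwadekar \cite{B} proved the following statement for local rings of smooth
algebras over an infinite perfect field, and for power series rings over a
field.

\begin{corollary}
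Let $A$ be any regular local ring of dimension $d\ge3$. Then every maximal
ideal of $A[T]$ is a complete intersection.
\end{corollary}

\begin{proof}
A maximal ideal $M$ has height $n=d$ or $n=d+1$, and $M/M^2$ has a basis of $n$
elements. By (\ref{rel}) and part (b) of Theorem \ref{main}, this basis lifts
to generators of $M$.
\end{proof}

We close by showing that the range cannot be enlarged. For $n=2$ there is an
example in (\cite{BS}, Example 3.15). The one below is an algebraic form of the
classical linking number obstruction.

\begin{example}\label{sharp}
Let $n\ge2$ and $A=\mathbb R[x,y]$, where $x$ and $y$ each consist of $n-1$
variables. Thus $2n=d+2$. Put
\[q_1=T^2\textstyle\sum y_i^2+(T-2)^2-1,\qquad
q_2=T^2\textstyle\sum x_i^2+(T-3)^2-1,\]
and let $I_1=(x,q_1)$ and $I_2=(y,q_2)$. The ideals $I_1$, $I_2$ and $(T)$ are
pairwise comaximal, and $I=I_1\cap I_2$ defines a smooth variety of codimension
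$n$. Define $\phi:A[T]^n\surj I/(I^2T)$ to be $(x,q_1)$ modulo $I_1^2$,
$(y,q_2)$ modulo $I_2^2$, and $(1,0,\dots,0)$ modulo $T$.

Suppose $\phi$ has a surjective lift $F$. For small $\epsilon>0$, the real
points with $x=0$ and $q_1\le-\epsilon$ form an $n$-dimensional ball. On this
ball $F$ vanishes only at $y=0$, $T=2$, and this zero is nondegenerate. So
$F/|F|$ has degree $\pm1$ on the boundary sphere. But on that sphere the last
coordinate of $F$ is $-\epsilon+O(\epsilon^2)<0$, so the degree is $0$. This
contradiction shows that $\phi$ has no surjective lift.
\end{example}

\end{document}
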